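\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cH{{\cal H}}
\def\bF{{\bf F}}
\def\bG{{\bf G}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\begin{document}

\title{Coloring $H$-free hypergraphs of every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m_k(\cH)$ be the least number of edges in an $r$-uniform hypergraph that is not $k$-colorable and contains no member of the finite family $\cH$. Bohman, Frieze and Mubayi gave a general upper bound on $m_k(\cH)$ in which the exponent of $k$ always exceeds $r$. When is the true exponent equal to $r$? We prove the following for every $r\ge3$.

\noindent
$\bullet$ We have $m_k(\cH)=k^{r+o(1)}$ if and only if no member of $\cH$ lies in an iterated blow-up of an edge. In that case $m_k(\cH)\le k^r\exp(O((\log k)^{1-\delta}))$ with $\delta=1/(2h-3)$, where $h$ is the largest number of edges in a member of $\cH$.

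\noindent
$\bullet$ The Ramsey number of an $r$-uniform hypergraph $H$ versus a clique is polynomial if and only if $H$ lies in an iterated blow-up of an edge. This characterization was proposed by Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete and Yu. The case $r=3$ of both characterizations is due to Gishboliner, Hajebi and Li.

\noindent
$\bullet$ The form of the error term is best possible: $\delta$ cannot be taken independent of $\cH$. Indeed, for every $\e>0$ there is an $H$ whose Ramsey number is superpolynomial but at most $\exp((\log n)^{1+\e})$.
\end{abstract}

\section{Introduction}

By an $r$-graph we mean an $r$-uniform hypergraph. A set of vertices is independent if it contains no edge, and $\alpha(G)$ is the size of a largest independent set in $G$. The chromatic number of $G$ is the least number of independent sets that cover its vertices. For fixed $r$, the smallest $r$-graphs of chromatic number greater than $k$ have $\Theta(k^r)$ edges (see Alon~\cite{A}). This paper is about the following question.
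\smallskip

Which subhypergraphs can be forbidden without raising the exponent $r$?
\smallskip

Given a family $\cH$ of $r$-graphs, write $m_k(\cH)$ for the least number of edges in an $r$-graph of chromatic number greater than $k$ that has no member of $\cH$ as a (not necessarily induced) subhypergraph. Put $m_k(\cH)=\infty$ if there is no such $r$-graph, and abbreviate $m_k(\{H\})$ to $m_k(H)$. If $H$ has at least two edges, let $\rho(H)$ be the maximum of $(e(H')-1)/(v(H')-r)$ over all $H'\subset H$ with at least two edges, and call $H$ balanced if $H$ itself attains the maximum. The main theorem of \cite{BFM} is the following bound, obtained by deleting edges from a random $r$-graph.

\begin{theorem} {\bf (Bohman--Frieze--Mubayi \cite{BFM})} \label{bfm}
Let $\cH$ be a finite family of balanced $r$-graphs with $\rho=\min_{H\in\cH}\rho(H)>1/(r-1)$. Then
$$m_k(\cH)=O\left((k^{r-1}\log k)^{(r-1/\rho)/(r-1-1/\rho)}\right).$$
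\end{theorem}

The exponent of $k$ here is $r+1/((r-1)\rho-1)$. The same authors showed that for cliques with $r\ge3$ the correct exponent is $r$, and they asked for a description of all 3-graphs $H$ with $m_k(H)=k^{3+o(1)}$. Gishboliner, Hajebi and Li~\cite{GHL} recently gave one, in terms of the following notion.

\begin{definition}
Let $B_0$ be a single vertex. Let $B_t$ be the $r$-graph obtained from $r$ disjoint copies of $B_{t-1}$ by adding all $r$-sets with one vertex in each copy. An $r$-graph is {\em iterated $r$-partite} if it is isomorphic to a subhypergraph of some $B_t$.
\end{definition}

Our main result lowers the exponent in Theorem~\ref{bfm} to $r$, in every uniformity and for every finite family for which this is possible.

\begin{theorem} \label{main}
Fix $r,h\ge3$ and let $\cH$ be a finite family of $r$-graphs, each with at most $h$ edges.

\noindent
{\rm (a)} If no member of $\cH$ is iterated $r$-partite, then for some $C=C(r,h)$ and all large $k$,
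$$m_k(\cH)\le k^r\exp\left(C(\log k)^{1-1/(2h-3)}\right).$$
{\rm (b)} If some member of $\cH$ is iterated $r$-partite, then $m_k(\cH)\ge k^{r+c}$ for some $c=c(\cH)>0$ and all large $k$.

\noindent
Thus $m_k(\cH)=k^{r+o(1)}$ if and only if no member of $\cH$ is iterated $r$-partite.
\end{theorem}

Every graph is iterated 2-partite, which accounts for the difference between graphs and hypergraphs noticed in \cite{BFM}.

\subsection{Ramsey numbers}
Let $R(H,n)$ be the least $N$ such that every $N$-vertex $r$-graph contains $H$ or has an independent set of size $n$. That $R(H,n)$ is polynomial in $n$ for iterated $r$-partite $H$ goes back to Erd\H os and Hajnal~\cite{EH72}. Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete and Yu~\cite{C8} conjectured the converse for $r=3$, and formulated the analogous statement for all $r$ in their concluding remarks. They proved it for 3-graphs with at most two tight components, and Conlon, He, Nie and Post~\cite{CHNP} extended this to five.

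Gishboliner, Hajebi and Li~\cite{GHL} then settled the case $r=3$. For a 3-graph $H$ with $h$ edges that is not iterated 3-partite, they obtained $R(H,n)\ge\exp(\Omega((\log n)^{1+1/(6h)}))$. Their proof uses the removal lemma of Fox and Lov\'asz~\cite{FL} for the equation $x+y+z=0$ over $\mathbb F_3$, which is tied to uniformity three. (They also announce a more general method of Hajebi, which we have not seen.) The case $r\ge4$ is recorded as open by Bai, Hu, Liu and Wang~\cite{BHLW}; see \cite{BHLW,C8} for special classes. We settle all uniformities by an elementary argument, which also improves the general bound for $r=3$.

\begin{theorem} \label{ramsey}
Fix $r\ge3$ and an $r$-graph $H$ with $h$ edges. If $H$ is iterated $r$-partite, then $R(H,n)\le n^{O(1)}$. Otherwise $h\ge3$ and
$$R(H,n)\ge\exp\left(\Omega\left((\log n)^{1+1/(2h-4)}\right)\right).$$
\end{theorem}

\subsection{The error term}
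The slowest superpolynomial growth of $R(H,n)$ that we know of in the literature is $\exp(\Theta(\log^2n))$, which is attained by infinitely many 3-graphs~\cite{CHNP}. It is natural to hope that nothing lies between polynomial growth and this rate. The error term in Theorem~\ref{main}(a) could then be replaced by $\exp(O(\sqrt{\log k}))$. We show that this is false, and that no other fixed power of $\log k$ below one will do.

\begin{theorem} \label{sharp}
For every $r\ge3$ and $0<\e<1$ there is an $r$-graph $H$, not iterated $r$-partite, such that for all large $n$ and $k$,
$$R(H,n)\le\exp\left((\log n)^{1+\e}\right)\qquad\hbox{and}\qquad m_k(H)\ge k^r\exp\left((\log k)^{1-\e}\right).$$
\end{theorem}

So Theorems~\ref{main}(a) and \ref{ramsey} are best possible apart from the speed at which the exponents of the logarithms tend to one as $h\to\infty$. Together, Theorems~\ref{ramsey} and \ref{sharp} show that infinitely many growth rates of $R(H,n)$ lie strictly between polynomial and $\exp(\Theta(\log^2 n))$.

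\subsection{Projective planes}
The Fano plane $F$ was singled out in \cite{BFM}, where Theorem~\ref{bfm} gives the exponent $7/2$. By \cite{GHL} we have $m_k(F)=k^{3+o(1)}$, and the bound there, applied to $F$ minus a line, gives $\log R(F,n)=\Omega((\log n)^{37/36})$. A single step of our construction does considerably better.

\begin{theorem} \label{planes}
Let $H$ be obtained from a projective plane with lines of size $r\ge3$ by deleting at most one line. Then
$$m_k(H)\le k^r\exp\left(O\left((\log k)^{2/3}\right)\right)\qquad\hbox{and}\qquad R(H,n)\ge\exp\left(\Omega\left((\log n)^{3/2}\right)\right).$$
\end{theorem}

Section~\ref{upper} gives the construction and proves Theorem~\ref{main}(a). Section~\ref{lower} completes the proofs of Theorems~\ref{main} and \ref{ramsey}. Theorems~\ref{sharp} and \ref{planes} are proved in Sections~\ref{error} and \ref{proj}, and we close with some open problems. Throughout, $r\ge3$ is fixed and $[t]=\{1,\ldots,t\}$.

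\section{General upper bound: Proof of Theorem \ref{main}(a)}\label{upper}

It will be useful later to allow smaller edges, so from now on a {\em hypergraph} has edges of sizes between $2$ and $r$. A coloring of its vertices with colors from $[r]$ is {\em admissible} if every edge receives either one color or all $r$ colors. A hypergraph is {\em rigid} if it has at least two vertices and all of its admissible colorings are constant. A rigid hypergraph has no isolated vertex. An $r$-graph is $r$-partite if it has an $r$-coloring in which every edge receives all the colors, and such an $r$-graph is not rigid. In particular, a rigid $r$-graph has at least three edges.

\begin{lemma} \label{rigid}
An $r$-graph is iterated $r$-partite if and only if it has no rigid subhypergraph.
\end{lemma}

\noindent
{\bf Proof.} Coloring the $r$ copies of $B_{t-1}$ in $B_t$ with different colors is admissible. Hence a rigid subhypergraph of $B_t$ lies in a copy of $B_{t-1}$, and by induction in $B_0$, which is absurd. Conversely, let $H$ have at least two vertices and no rigid subhypergraph. Take a nonconstant admissible coloring of $H$. By induction on the number of vertices, the $r$-graphs induced by the color classes all embed in some $B_t$, and then $H$ embeds in $B_{t+1}$. \qed

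We will remove small rigid subhypergraphs in rounds. Each round takes a lexicographic power of the previous $r$-graph and thins it at random, so that any surviving rigid subhypergraph projects to a smaller one. This scheme is used by Conlon, He, Nie and Post~\cite{CHNP}, who thin by labeling pairs of vertices and thereby reduce the 3-uniform problem to linear hypergraphs. We instead label single vertices, independently at each level, by the vertices of an $r$-graph of large girth. The use of many independent random maps to defeat a union bound is in the spirit of Alon and R\"odl~\cite{AR}.

A cycle of length $j\ge2$ consists of distinct vertices $y_1,\ldots,y_j$ and distinct edges $e_1,\ldots,e_j$ with $y_i,y_{i+1}\in e_i$ for all $i$ modulo $j$. An $r$-graph without cycles is $r$-partite, as one sees by coloring greedily along its incidence forest. The next lemma is a standard application of the deletion method (compare \cite{EH66,BHLW}).

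\begin{lemma} \label{girth}
For every $h\ge2$ there is an integer $D=D(r,h)$ such that for every integer $u\ge2$ there is an $r$-graph $T$ on $Q=u^D$ vertices with these properties:

\noindent
{\rm (i)} $T$ has no cycle of length at most $h$;

\noindent
{\rm (ii)} for all $A_1,\ldots,A_r\subset V(T)$ of size at least $Q/u$, not necessarily disjoint, $T$ has an edge $\{y_1,\ldots,y_r\}$ with $y_j\in A_j$ for all $j$.
\end{lemma}

\noindent
{\bf Proof.} Put $\sigma=1/(2h)$ and $w=\lfloor Q/(ru)\rfloor$. Take $D$ so large that, for every $u\ge2$, the number $Q$ is large, $w\ge Q/(2ru)$ and $(2ru)^r\le Q^{\sigma/2}$. Consider the random $r$-graph on $2Q$ vertices with edge probability $p=Q^{1-r+\sigma}$. The expected number of cycles of length at most $h$ is at most $\sum_{j=2}^h(2Q)^{j(r-1)}p^j=O(Q^{1/2})$. The probability that there are $r$ disjoint $w$-sets with no edge meeting all of them is at most
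$$(r+1)^{2Q}\exp(-pw^r)\le(r+1)^{2Q}\exp(-Q^{1+\sigma/2})<1/2.$$
So some outcome has no such sets and at most $Q$ short cycles. Delete exactly $Q$ vertices, including one from each short cycle. Now (i) holds, and (ii) holds because any $r$ sets of size at least $Q/u$ contain pairwise disjoint $w$-sets. \qed

Here is one round of the construction.

\begin{lemma} \label{key}
For every $h\ge2$ there is $C=C(r,h)$ with the following property. Let $G_0$ be an $r$-graph on $M\ge2$ vertices with $\alpha(G_0)=a$, and let $\ell$ be a positive integer. Then there is an $r$-graph $G$ on $M^{\ell^2}$ vertices such that

\noindent
{\rm (i)} $\alpha(G)\le(2a)^{\ell^2}M^{C\ell}$;

\noindent
{\rm (ii)} for every $F\subset G$ with $1\le e(F)\le h$ there is a map $\pi:V(F)\to V(G_0)$ that sends each edge of $F$ either to a single vertex or onto an edge of $G_0$. Moreover, there is at least one edge of the second kind, and the edges of the second kind form an $r$-partite $r$-graph.
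\end{lemma}

\noindent
{\bf Proof.} Let $V(G_0)=[M]$, $d=\ell^2$ and $u=M^{3\ell}$, and take $T$ and $Q=M^{3D\ell}$ from Lemma~\ref{girth}. The vertices of $G$ are the words $x=x_1\ldots x_d\in[M]^d$. For all $i\in[d]$ and all $x$, choose labels $\phi_i(x)\in V(T)$ uniformly and independently. The words $x^1,\ldots,x^r$ form an edge of $G$, of {\em level} $i$, if they agree in their first $i-1$ letters and
$$\{x^1_i,\ldots,x^r_i\}\in E(G_0)\qquad\hbox{and}\qquad\{\phi_i(x^1),\ldots,\phi_i(x^r)\}\in E(T).$$

Property (ii) holds for every choice of labels. Let $i$ be the least level of an edge of $F$, and put $\pi(x)=x_i$. Edges of larger level go to single vertices, and edges of level $i$ go onto edges of $G_0$. The map $\phi_i$ sends the edges of level $i$ onto at most $h$ edges of $T$. These contain no cycle, so they form an $r$-partite $r$-graph, and we pull its $r$-partition back along $\phi_i$.

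We turn to (i). Let $X\subset[M]^d$. For a word $w$ of length $i\in[d]$, let $X_w$ be the set of members of $X$ that begin with $w$. Say that $w$ is {\em heavy} if $|X_w|\ge Q$. Say that $w$ is {\em rich} if $|\phi_i(X_w)|\ge Q/u$, and {\em poor} otherwise. We claim that with positive probability every nonempty $X$ satisfies
\begin{equation}\label{poor}
\sum_{w\ \rm heavy\ and\ poor}|X_w|<\ell|X|.
\end{equation}
Fix $X$ with $|X|=n$. Which words are heavy does not depend on the labels, and there are at most $dn/Q$ of them. Suppose that (\ref{poor}) fails. For each heavy $w$ of length $i$, put $A_w=\phi_i(X_w)$ if $w$ is poor, and $A_w=V(T)$ otherwise. There are at most $(2^Q)^{dn/Q}=2^{dn}$ possibilities for the list $(A_w)$. Any one possibility confines at least $\ell n$ distinct labels $\phi_i(x)$ to prescribed sets of size less than $Q/u$, so it occurs with probability at most $u^{-\ell n}=M^{-3dn}$. The probability that (\ref{poor}) fails for some $X$ is therefore at most
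$$\sum_{n=1}^{M^d}M^{dn}2^{dn}M^{-3dn}\le\sum_{n=1}^{M^d}2^{-n}<1.$$
Fix labels for which (\ref{poor}) always holds, and let $X$ be a nonempty independent set in $G$.

Every word $w$ of length less than $d$, including the empty word, has at most $a$ rich one-letter extensions. Otherwise there would be an edge $\{b_1,\ldots,b_r\}$ of $G_0$ with $wb_1,\ldots,wb_r$ all rich. Lemma~\ref{girth}(ii) would then give $x^j\in X_{wb_j}$, $j\in[r]$, forming an edge of $G$.

By (\ref{poor}), at least half of the words $x\in X$ have fewer than $2\ell$ prefixes that are both heavy and poor. For such an $x$, let $w(x)$ be its shortest nonempty prefix that is not heavy; it exists since $x$ itself is not heavy. At most $2\ell$ of the nonempty prefixes of $w(x)$, itself included, are poor. We count the possible words $w(x)$ by choosing the length $i$, then the lengths of the poor prefixes, and then the letters from left to right. This gives at most
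$$\sum_{i=1}^d2^ia^iM^{2\ell}\le2(2a)^dM^{2\ell}$$
possibilities. Each of them is a prefix of fewer than $Q$ members of $X$. Hence
$$|X|\le4Q(2a)^dM^{2\ell}\le(2a)^dM^{(3D+4)\ell}.$$
\qed

\begin{lemma} \label{local}
Fix $h\ge3$. For every large $N$ there is an $N$-vertex $r$-graph $G$ with
$$\log\alpha(G)=O\left((\log N)^{1-1/(2h-3)}\right)$$
in which every subhypergraph with at most $h$ edges is iterated $r$-partite.
\end{lemma}

\noindent
{\bf Proof.} Let $\ell=\lceil(\log_2N)^{1/(2h-3)}\rceil$. Let $G_2$ be the complete $r$-graph on $2^\ell$ vertices. For $3\le s\le h$, obtain $G_s$ by applying Lemma~\ref{key} to $G_{s-1}$, always with the same $\ell$ and $h$. Then $\log_2v(G_s)=\ell^{2s-3}$. Since $\alpha(G_2)=r-1$ and
$$\log_2\alpha(G_s)\le\ell^2\left(1+\log_2\alpha(G_{s-1})\right)+C\ell^{2s-4},$$
we get $\log\alpha(G_s)=O(\ell^{2s-4})$.

We show by induction that $G_s$ has no rigid subhypergraph with at most $s$ edges. This is clear for $s=2$. Suppose that $s\ge3$ and that $F\subset G_s$ is rigid with at most $s$ edges. Take $\pi$ from Lemma~\ref{key}(ii). Let $F'\subset G_{s-1}$ have vertex set $\pi(V(F))$, and let its edges be the images of the edges of the second kind. As $F$ is not $r$-partite, some edge of $F$ goes to a single vertex, so $1\le e(F')\le s-1$. If $f$ is an admissible coloring of $F'$, then $f\circ\pi$ is an admissible coloring of $F$, and so $f$ is constant. Thus $F'$ is rigid, contrary to the induction hypothesis.

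By Lemma~\ref{rigid}, any $N$ vertices of $G_h$ induce a suitable $G$. \qed

\noindent
{\bf Proof of Theorem \ref{main}(a).} Put $\theta=1-1/(2h-3)$. For every large $N$, Lemma~\ref{local} gives an $\cH$-free $r$-graph $G$ on $N$ vertices with $\alpha(G)\le\exp(C(\log N)^\theta)$, where $C=C(r,h)$. Take $N=\lceil k\exp(2C(\log k)^\theta)\rceil$. For large $k$ we have $(\log N)^\theta<2(\log k)^\theta$, so the chromatic number of $G$ is at least $N/\alpha(G)>k$. Finally, $G$ has at most $N^r\le k^r\exp(3rC(\log k)^\theta)$ edges. \qed

\section{Iterated partite hypergraphs}\label{lower}

In this section we prove Theorems~\ref{main}(b) and \ref{ramsey}. The tools are known, but Section~\ref{error} needs them in a slightly more general form, so we include the proofs.

The first lemma turns independent sets into lower bounds for $m_k$. The argument is the one used in \cite{BFM} for independent neighborhoods; see also Cherkashin, Gordeev and Strukov~\cite{CGS}. It rests on the theorem of Erd\H os and Lov\'asz~\cite{EL} that an $r$-graph of maximum degree at most $t^{r-1}/(4r)$ is $t$-colorable.

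\begin{lemma} \label{color}
Let $k\ge6$ and $t=\lfloor k/3\rfloor$, and suppose that $R(H,n)\le t$. Then $m_k(H)>nt^r/(4r^2)$.
\end{lemma}

\noindent
{\bf Proof.} Let $G$ be $H$-free with at most $nt^r/(4r^2)$ edges. Color the vertices of degree at most $t^{r-1}/(4r)$ with $t$ colors. At most $nt$ vertices remain. As long as at least $t$ of them are uncolored, give a new color to an independent set of $n$ uncolored vertices. This uses at most $t$ colors. Give each of the fewer than $t$ vertices that are left a color of its own. In all we have used at most $3t\le k$ colors. \qed

With $n=1$ this recovers the bound $m_k(H)=\Omega(k^r)$. The next two lemmas are a version of the substitution argument of Alon, Pach and Solymosi~\cite{APS}; for hypergraphs see Fox and He~\cite{FH} and \cite{CHNP}.

A {\em $q$-structure} $\bG=(G_1,\ldots,G_q)$ is a list of $q$ hypergraphs on a common nonempty vertex set. A hypergraph is a 1-structure. A {\em copy} of $\bF=(F_1,\ldots,F_q)$ in $\bG$ is an injection $z:V(\bF)\to V(\bG)$ that sends edges of $F_i$ to edges of $G_i$ for every $i$. Given a copy $z$ and $v\in V(\bF)$, a vertex $y$ is a {\em $v$-twin} if changing the value $z(v)$ to $y$ again gives a copy. Note that $z(v)$ is a $v$-twin, and no other vertex in the image of $z$ is. A family $\cF$ of $q$-structures is {\em $m$-unavoidable} in $\bG$ if every set of at least $m$ vertices of $\bG$ contains a copy of a member of $\cF$.

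\begin{lemma} \label{twins}
For every finite family $\cF$ there is a constant $C\ge1$ such that the following holds for all integers $m\ge2$. If $\cF$ is $m$-unavoidable in $\bG$, then every set $Y$ of at least $m$ vertices contains a copy of some $\bF\in\cF$ that has at least $|Y|/m^C$ $v$-twins in $Y$ for every $v\in V(\bF)$.
\end{lemma}

\noindent
{\bf Proof.} Let $N=|Y|$. A random $m$-subset of $Y$ contains a given $p$-set with probability at most $(m/N)^p$. Hence some $\bF\in\cF$, with $p$ vertices say, has at least $N^p/(|\cF|m^p)$ copies in $Y$. Put $\lambda=N/(p|\cF|m^p)$. For each $v$, fewer than $N^{p-1}\lambda$ of these copies have fewer than $\lambda$ $v$-twins in $Y$. Summing over $v$, we see that some copy has at least $\lambda$ $v$-twins in $Y$ for every $v$. \qed

To {\em substitute} $\bF'$ for a vertex $v$ of $\bF$, replace $v$ by a disjoint copy of $\bF'$, and replace each edge $e\ni v$ of each $F_i$ by all the sets $(e\setminus\{v\})\cup\{y\}$ with $y\in V(\bF')$. Let $\cF[\cF']$ be the family of structures obtained from a member of $\cF$ by substituting, for each of its vertices in turn, some member of $\cF'$.

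\begin{lemma} \label{subst}
For all finite families $\cF,\cF'$ there is a constant $C$ such that the following holds for all integers $m\ge2$. If $\cF$ and $\cF'$ are $m$-unavoidable in $\bG$, then $\cF[\cF']$ is $m^C$-unavoidable in $\bG$.
\end{lemma}

\noindent
{\bf Proof.} Number the vertices of each member of $\cF$, and let $\cF_j$ be the family obtained by substituting only for the vertices numbered at most $j$. Suppose that $\cF_j$ is $m_j$-unavoidable, where $m_j\ge m$. By Lemma~\ref{twins} there is a constant $C_j$ such that every set $Y$ of at least $m_j^{C_j}$ vertices contains a copy of a member of $\cF_j$ with at least $m$ $v$-twins in $Y$ for every $v$. If this member has an original vertex $v$ numbered $j+1$, find a copy of a member of $\cF'$ among the $v$-twins in $Y$. In either case $Y$ contains a copy of a member of $\cF_{j+1}$. The lemma follows after a bounded number of steps. \qed

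\noindent
{\bf Proof of Theorem \ref{ramsey}.} In an $r$-graph with no independent set of size $n$, the single edge $B_1$ is $n$-unavoidable. Since $B_t$ arises by substituting $B_{t-1}$ for every vertex of $B_1$, Lemma~\ref{subst} gives $R(B_t,n)\le n^{O(1)}$ for each fixed $t$. If $H$ is not iterated $r$-partite, then $h\ge3$ by Lemma~\ref{rigid}. Apply Lemma~\ref{local} with $N=\lfloor\exp(c(\log n)^{1+1/(2h-4)})\rfloor$. For a small enough constant $c>0$, we get an $H$-free $r$-graph on $N$ vertices with independence number less than $n$. \qed

\noindent
{\bf Proof of Theorem \ref{main}(b).} Let $H\in\cH$ be iterated $r$-partite, so that $R(H,n)\le n^C$ for some $C$ and all $n\ge2$. Lemma~\ref{color} with $n=\lfloor t^{1/C}\rfloor$ gives $m_k(\cH)\ge m_k(H)=\Omega(k^{r+1/C})$. \qed

\section{The error term}\label{error}

In this section we prove Theorem~\ref{sharp}. We first find some rigid subhypergraph of bounded size, and afterwards replace the finitely many possibilities by a single $r$-graph. Both steps use the following observation about an admissible coloring $f$:
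\begin{equation}\label{same}
\hbox{if $x,y\notin Z$, and $Z\cup\{x\}$ and $Z\cup\{y\}$ are edges, then $f(x)=f(y)$.}
\end{equation}
Indeed, if $f$ is constant on $Z$, then each of the two edges has at most $2<r$ colors and so is monochromatic. Otherwise both edges have all $r$ colors, and $x$ and $y$ receive the one color missing from $Z$.

The induction requires us to treat several hypergraphs at once. A set $S$ is {\em rigid} in the $q$-structure $\bG$ if all the induced hypergraphs $G_1[S],\ldots,G_q[S]$ are rigid.

\begin{definition}
A real number $\beta>1$ is {\em sufficient} if for every $q$ there are $s$ and $n_0$ such that the following holds for all $n\ge n_0$. Every $q$-structure with at least $\exp((\log n)^\beta)$ vertices and with $\alpha(G_i)<n$ for all $i$ has a rigid set of size at most $s$.
\end{definition}

\begin{lemma} \label{boot}
Suppose that $\gamma>2$, or that $\gamma>2-1/\beta$ for some sufficient $\beta$. Then $\gamma$ is sufficient.
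\end{lemma}

The plan is to find a few large sets on each of which admissible colorings are forced to be constant, and then to join these sets by edges. The sets that we find at first are too small to be joined, and we use the sufficiency of $\beta$ to merge them into larger ones. The choice of $X$ below is modeled on the critical graphs used for the Erd\H os--Hajnal conjecture, as in \cite{CSSS}. The repeated enlargement is reminiscent of Seymour's region growing~\cite{S}, and Nguyen, Scott and Seymour~\cite{NSS} obtain bounds of a similar shape for graphs without a long induced path.
\medskip

\noindent
{\bf Proof of Lemma \ref{boot}.} Fix $q$, let $n$ be large and put $L=\log n$. Let $\bG$ be a $q$-structure with at least $\exp(L^\gamma)$ vertices and with $\alpha(G_i)<n$ for all $i$. No constant below, and no lower bound required of $n$, depends on $\bG$.

Put $K=L^{\gamma-1}/(2q)$ and $\Phi(Y)=\prod_{i=1}^q\alpha(G_i[Y])$. Choose a nonempty set $X$ of vertices that maximizes $|X|/\Phi(X)^K$. Comparing $X$ with the whole vertex set gives
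$$|X|\ge\exp(L^\gamma)/n^{qK}=\exp(L^\gamma/2),$$
which exceeds any fixed power of $n$, since $\gamma>1$. Say that an edge {\em crosses} a collection of disjoint sets if it lies in their union but not in any one of them.

\begin{claim} \label{cross}
Let $Y_1,\ldots,Y_t$ be disjoint subsets of $X$, each of size greater than $t^{-K}|X|$. Then every $G_i$ has an edge that crosses $Y_1,\ldots,Y_t$.
\end{claim}

\noindent
{\bf Proof.} No factor of $\Phi$ increases when we pass to a subset. So by the choice of $X$,
$$\frac{\alpha(G_i[Y_j])}{\alpha(G_i[X])}\ge\frac{\Phi(Y_j)}{\Phi(X)}\ge\left(\frac{|Y_j|}{|X|}\right)^{1/K}>\frac1t.$$
Hence a union of maximum independent sets of $G_i[Y_1],\ldots,G_i[Y_t]$ is too large to be independent in $G_i$. Any edge inside it is crossing. \qed

Let $A^1,\ldots,A^p$ be disjoint nonempty subsets of $X$ of equal size, where $2\le p\le r^q$, and let $A$ be their union. Call $W\subset A$ {\em aligned} if, for every $i$, every admissible coloring of $G_i[W]$ is constant on each of the sets $W\cap A^j$. We call $A$, with its parts $A^1,\ldots,A^p$, a {\em $c$-frame} if every $U\subset A$ lies in an aligned set of size at most $c|U|$. The {\em width} of the frame is $|A^1|/|X|$. For $x\ge0$ consider the following statement.

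\begin{quote}
$P(x)$: For every $0<\eta\le1$ there is a constant $c$ such that, for large $n$, every $Y\subset X$ with $|Y|\ge\eta|X|$ contains a $c$-frame of width at least $\exp(-cL^x)$.
\end{quote}

\begin{claim} \label{start}
$P(1)$ holds.
\end{claim}

\noindent
{\bf Proof.} Let $\cE_i$ be the family of $q$-structures on between $2$ and $r$ vertices whose only edge is the whole vertex set, placed in the $i$th hypergraph. Each $\cE_i$ is $n$-unavoidable in $\bG$. By Lemma~\ref{subst}, the family $\cE=\cE_1[\cE_2[\cdots[\cE_q]\cdots]]$ is $n^{O(1)}$-unavoidable. A member of $\cE$ has between $2$ and $r^q$ vertices, and each of its vertices lies in an edge of each of its $q$ hypergraphs.

By Lemma~\ref{twins}, $Y$ contains a copy $z$ of a member of $\cE$, with vertex set $[p]$ say, that has at least $|Y|/n^{O(1)}$ $j$-twins in $Y$ for each $j\in[p]$. Losing a further constant factor, we can choose disjoint sets $A^1,\ldots,A^p\subset Y$ of the same size, at least $|X|/n^{O(1)}$, such that $A^j$ consists of $j$-twins and contains $z(j)$. Let $U$ be a nonempty subset of their union, and put $W=U\cup z([p])$. By (\ref{same}), an admissible coloring of $G_i[W]$ gives each vertex of $W\cap A^j$ the color of $z(j)$. So $W$ is aligned, and $|W|\le(p+1)|U|$. \qed

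\begin{claim} \label{merge}
Let $\beta$ be sufficient, $x\ge\gamma-1$ and $x'=\beta(x-\gamma+1)$. Then $P(x)$ implies $P(x')$.
\end{claim}

\noindent
{\bf Proof.} Let $s\ge2$ and $n_0$ be given by the sufficiency of $\beta$ for $qr^q$ hypergraphs. They also serve for fewer hypergraphs, since repetitions are allowed. Let $Y\subset X$ with $|Y|\ge\eta|X|$. Using $P(x)$ with $\eta/2$, greedily choose disjoint $c$-frames in $Y$, each of width at least $\exp(-cL^x)$, until they cover at least $\eta|X|/2$ vertices. For some $p$, the chosen frames with exactly $p$ parts have total width at least $\eta/(2r^{2q})$. Denote these frames by $A_u=A_u^1\cup\cdots\cup A_u^p$, where $u\in I$.

For $i\in[q]$ and $j\in[p]$ define a hypergraph $G_{ij}$ on $I$ as follows. Whenever an edge $e$ of $G_i$ crosses the sets $A_u^j$, $u\in I$, we make $\{u:e\cap A_u^j\ne\emptyset\}$ an edge of $G_{ij}$, and we call $e$ a {\em witness} for it. These edges have sizes between $2$ and $r$. Let
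$$t=\max\left\{n_0,\ \lfloor\exp(cL^x/K)\rfloor+1\right\}\qquad\hbox{and}\qquad\tau=\lceil\exp((\log t)^\beta)\rceil.$$
Then $\log t=O(L^{x-\gamma+1})$, so $\log\tau=O(L^{x'})$. By Claim~\ref{cross}, $\alpha(G_{ij})<t$ for all $i$ and $j$. Call $S\subset I$ a {\em link} if $|S|\le s$ and every $G_{ij}[S]$ is rigid. Since $\beta$ is sufficient, every $\tau$-subset of $I$ contains a link.

Join two elements of $I$ if they lie in a common link. A maximal independent set in this graph has fewer than $\tau$ elements, and their closed neighborhoods cover $I$. Hence there is $u_0\in I$ whose closed neighborhood $J$ indexes frames of total width at least
$$\frac{\eta}{2r^{2q}\tau}=\exp(-O(L^{x'})).$$
Put $A^j=\bigcup_{u\in J}A_u^j$ for $j\in[p]$. These sets are disjoint and of equal size. It remains to show that they are the parts of an $O(1)$-frame $A$.

Let $U\subset A$. For each vertex of $U$ that lies in some $A_u$ with $u\ne u_0$, choose a link containing $u$ and $u_0$. All these links lie in $J$. For each chosen link $S$, each pair $i,j$ and each edge of $G_{ij}[S]$, choose a witness. Let $U'\subset A$ be the union of $U$ and all the chosen witnesses. For each $u\in J$ extend $U'\cap A_u$ to a set $W_u$ that is aligned in the frame $A_u$ and has size at most $c|U'\cap A_u|$. Then $W=\bigcup_{u\in J} W_u$ contains $U$, and
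$$|W|\le c(1+qp2^sr)|U|.$$

We check that $W$ is aligned in $A$. If no link was chosen, then $W=W_{u_0}$ and there is nothing to prove. Otherwise $W$ meets only frames indexed by the chosen links. Fix $i$, $j$ and an admissible coloring $f$ of $G_i[W]$. Let $S$ be a chosen link and $u\in S$. The set $W\cap A_u^j$ is nonempty, because $u$ is not isolated in $G_{ij}[S]$. As $W_u$ is aligned, $f$ takes a single value $g(u)$ on this set. An edge of $G_{ij}[S]$ has the same set of colors under $g$ as its chosen witness has under $f$. So $g$ is admissible on $G_{ij}[S]$, and therefore constant on $S$. Every chosen link contains $u_0$, so $f$ equals $g(u_0)$ on all of $W\cap A^j$. \qed

We now deduce that $P(x)$ holds for some $x<\gamma-1$. If $\gamma>2$, this is Claim~\ref{start}. Otherwise, for $\gamma-1\le x\le1$ the number $x'$ in Claim~\ref{merge} satisfies
$$x-x'=\beta(\gamma-1)-(\beta-1)x\ge\beta(\gamma-2+1/\beta)>0.$$
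So starting from $x=1$, a bounded number of applications of Claim~\ref{merge} brings $x$ below $\gamma-1$.

For large $n$ we thus have a $c$-frame, with $c$ a constant and parts $A^1,\ldots,A^p$, whose width is at least $\exp(-cL^x)>2^{-K}$. For all $i\in[q]$ and $2\le j\le p$, Claim~\ref{cross} gives an edge $e_{ij}$ of $G_i$ that crosses $A^1,A^j$. Extend the union of these edges to an aligned set $W$, so that $2\le|W|\le cqr^{q+1}$. An admissible coloring of $G_i[W]$ is constant on each $W\cap A^j$, so it uses at most $2<r$ colors on $e_{ij}$. Hence $e_{ij}$ is monochromatic for every $j$, and the coloring is constant. Thus $W$ is rigid in $\bG$, which proves the lemma. \qed

The next lemma lets us pass from a finite family to a single $r$-graph. A {\em matching} is an $r$-graph that is a disjoint union of edges.

\begin{lemma} \label{single}
Let $\cF=\{F_1,\ldots,F_t\}$ be a nonempty family of rigid $r$-graphs. There are a rigid $r$-graph $H$ and a matching $M$ such that every member of $\cF[\{M\}]$ contains $H$.
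\end{lemma}

\noindent
{\bf Proof.} Let $V=V(F_1)\times\cdots\times V(F_t)$. Let $e_1,\ldots,e_b$ be all the $r$-subsets of $V$ that project onto an edge in one coordinate and to a single vertex in every other coordinate. The vertex set of $H$ is $V\times[b]$, and $\pi_i$ denotes its projection to $V(F_i)$. The edges of $H$ are of two types:

\noindent
(I) all $r$-sets $e$ such that $\pi_i(e)$ is an edge of $F_i$ for every $i$;

\noindent
(II) the pairwise disjoint sets $e_j\times\{j\}$ for $j\in[b]$.

Let $f$ be an admissible coloring of $H$, and let $x\in V$. No $F_i$ has an isolated vertex, so there is an $(r-1)$-set $Z$ such that $Z\cup\{(x,j)\}$ is an edge of type (I) for every $j$. By (\ref{same}), $f(x,j)$ does not depend on $j$; call it $g(x)$. The edges of type (II) show that when all coordinates but the $i$th are fixed, $g$ is an admissible coloring of $F_i$, and hence is constant. So $g$ is constant on $V$, and $H$ is rigid.

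Let $M$ be a matching with $v(H)$ edges, and fix $i$. The map $\pi_i$ sends each edge of $H$ onto an edge of $F_i$ or to a single vertex. The edges sent to a single vertex are of type (II), so they are pairwise disjoint. Thus each fiber of $\pi_i$ induces an $r$-graph that embeds in $M$. It follows that $H$ embeds in the $r$-graph obtained by substituting $M$ for every vertex of $F_i$. \qed

\noindent
{\bf Proof of Theorem \ref{sharp}.} Every $\beta>1+1/j$ is sufficient, for each positive integer $j$. This follows from Lemma~\ref{boot} by induction on $j$, since $2-1/(1+1/j)=1+1/(j+1)$. In particular $1+\e/2$ is sufficient. Let $s$ be the corresponding bound for $q=1$, and let $\cF$ be the family of all rigid $r$-graphs with at most $s$ vertices, up to isomorphism. It is nonempty, as one sees by applying the definition to a large complete $r$-graph. Take $H$ and $M$ from Lemma~\ref{single}. By Lemma~\ref{rigid}, $H$ is not iterated $r$-partite.

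Let $n$ be large, let $G$ be an $r$-graph with $\alpha(G)<n$, and put $m=\lceil\exp((\log n)^{1+\e/2})\rceil$. Then $\cF$ is $m$-unavoidable in $G$. So is $\{M\}$, because $M$ can be found greedily among any $n+v(M)$ vertices. By Lemma~\ref{subst}, there is a constant $C$ such that any $m^C$ vertices of $G$ contain $H$. Therefore
$$R(H,n)\le\exp\left((\log n)^{1+\e}\right)$$
for large $n$. Finally, apply Lemma~\ref{color} with $t=\lfloor k/3\rfloor$ and $n=\lfloor\exp((\log t)^{1/(1+\e)})\rfloor$. Since $1/(1+\e)>1-\e$, this gives $m_k(H)\ge k^r\exp((\log k)^{1-\e})$ for large $k$. \qed

\section{Projective planes}\label{proj}

In this section we prove Theorem~\ref{planes}. Recall that a projective plane with lines of size $r$ has $r^2-r+1$ points, each lying on $r$ lines.
\medskip

\noindent
{\bf Proof of Theorem \ref{planes}.} Apply Lemma~\ref{key}, with $h=e(H)$, to the complete $r$-graph on $2^\ell$ vertices. We obtain an $r$-graph $G$ with $2^{\ell^3}$ vertices and $\alpha(G)\le2^{O(\ell^2)}$. Suppose that $H\subset G$, and let $\pi$ be the map from Lemma~\ref{key}(ii). Call an edge {\em collapsed} if $\pi$ sends it to a single vertex. An edge on which $\pi$ is not injective is collapsed.

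Suppose that two edges $e_1,e_2$ are collapsed. They share a point $x$, so $\pi$ is constant on $e_1\cup e_2$. Any point $y$ outside $e_1\cup e_2$ lies on $r-1\ge2$ lines that miss $x$, and at least one of them is an edge of $H$. This edge meets $e_1\cup e_2$ in two points, so it is collapsed and $\pi(y)=\pi(x)$. Thus $\pi$ is constant, contrary to Lemma~\ref{key}(ii).

So at most one edge is collapsed, and Lemma~\ref{key}(ii) shows that the plane becomes $r$-partite when some two lines are deleted. Take the $(r-1)(r-2)$ points on neither of these lines, together with one point from each line other than their common point. Any two of the chosen points lie on a remaining line, so they all have different colors. This is impossible, because $(r-1)(r-2)+2>r$.

Hence $G$ is $H$-free. Taking $\ell=\lceil(\log_2N)^{1/3}\rceil$ and discarding vertices, we obtain for every large $N$ an $H$-free $r$-graph on $N$ vertices with independence number $\exp(O((\log N)^{2/3}))$. The two bounds now follow as in the proofs of Theorems~\ref{main}(a) and \ref{ramsey}. \qed

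\section{Concluding remarks and open problems}

We end with three questions that our results leave open.
\bigskip

\noindent
$\bullet$ Let $\delta_r(h)$ be the supremum of those $\delta\le1$ such that $m_k(H)\le k^r\exp(O((\log k)^{1-\delta}))$ for every $r$-graph $H$ with at most $h$ edges that is not iterated $r$-partite. Theorem~\ref{main} gives $\delta_r(h)\ge1/(2h-3)$, and Theorem~\ref{sharp} gives $\delta_r(h)\to0$ as $h\to\infty$. The $r$-graphs in Theorem~\ref{sharp} are very large, so the rate of convergence is far from determined.

\medskip
\noindent{\bf Problem.} Is $\delta_r(h)=\Theta(1/h)$ for fixed $r$?
\bigskip

\noindent
$\bullet$ Let $F^-$ be the Fano plane minus a line. Conlon, He, Nie and Post~\cite{CHNP} proved that $R(F^-,n)\le\exp(O(\log^2n))$. Together with Lemma~\ref{color} and Theorem~\ref{planes}, this gives
$$\Omega\left((\log k)^{1/2}\right)\le\log\frac{m_k(F^-)}{k^3}\le O\left((\log k)^{2/3}\right).$$

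\noindent{\bf Problem.} Find the correct power of $\log k$.
\bigskip

\noindent
$\bullet$ We have not improved Theorem~\ref{bfm} for families with an iterated $r$-partite member. No improvement of the exponent can cover all of them, since it is attained by $(r,l)$-systems and by $r$-graphs with independent neighborhoods (see \cite{BFM}).

\medskip
\noindent{\bf Problem.} For which iterated $r$-partite $H$ does Theorem~\ref{bfm} give the correct exponent of $k$?

\end{document}
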